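# Extriangulated and higher angulated categories need not embed in triangulated categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Krull–Schmidt extriangulated category with four indecomposable objects that admits no fully faithful exact functor to any triangulated category. There is an $n$-exangulated analogue for every $n$. We also answer two questions of Kvamme negatively. For every even $d\ge2$, an idempotent complete $(d+2)$-angulated category need not come from a $d$-cluster tilting subcategory of a triangulated category. For every $d\ge2$, the ambient triangulated category need not be unique. The last result uses a deformation theorem for triangulated categories, which also gives a bounded t-structure with no realization functor, disproves Bondarko's conjecture on strong weight complex functors, and solves a problem of Schwede.

## 1. Introduction

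Extriangulated categories [NP] axiomatize extension-closed subcategories of triangulated categories. Similarly, $(d+2)$-angulated categories [GKO] axiomatize $\Sigma^d$-stable $d$-cluster tilting subcategories. Both are special cases of $n$-exangulated categories [HLN]. The basic question is whether every category satisfying these axioms lives inside a triangulated category. Missing direct summands are no real obstacle: Klapproth, Msapato and Shah [KMS] proved that idempotent completion preserves the axioms.

### Known results

The known embedding theorems assume exactness or an enhancement.

- Topological and algebraic extriangulated categories are extension-closed subcategories of triangulated categories, by Klemenc [Kl] and Chen [Ch]. See also [Pa, §2].
- Kvamme [Kv] proved that weakly idempotent complete $d$-exact categories are $d$-cluster tilting in exact categories. He deduced that weakly idempotent complete *algebraic* $(d+2)$-angulated categories are $d$-cluster tilting in triangulated categories. He asked whether "algebraic" can be dropped [Kv, Question 2], and whether the ambient triangulated category is unique [Kv, Question 3].

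Triangulated categories without enhancements exist [MSS, RVdB, DM, HL], but these embed in themselves. Non-algebraic $(d+2)$-angulated categories exist [BJT], but that excludes only algebraic ambient categories. To my knowledge, the general embedding problem has remained open.

### New results

An **embedding** of an $n$-exangulated category $\mathcal C$ is a fully faithful additive functor to a triangulated category $\mathcal T$, written as an inclusion, with two properties.

1. $\mathcal T(\mathcal C,\Sigma^i\mathcal C)=0$ for $0<|i|<n$.
2. Each distinguished $n$-exangle $X_0\xrightarrow{d_0}\cdots\xrightarrow{d_n}X_{n+1}$ is spliced from a *tower* of distinguished triangles
$$Z_{j-1}\xrightarrow{f_{j-1}}X_j\xrightarrow{g_j}Z_j\xrightarrow{h_j}\Sigma Z_{j-1}\qquad(1\le j\le n),\tag{1}$$
where $Z_0=X_0$, $g_0=1$, $Z_n=X_{n+1}$, $f_n=1$ and $f_jg_j=d_j$.

This is how a $\Sigma^n$-stable $n$-cluster tilting subcategory sits in $\mathcal T$ [GKO, Theorem 1]. For $n=1$, an embedding is just a fully faithful functor sending conflations to parts of distinguished triangles.

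**Theorem A.** *For every $n\ge1$ there is a Krull–Schmidt $n$-exangulated category with $2n+2$ indecomposable objects that has no embedding. It can be chosen to have finite Hom-sets, or to be linear over any given field, or to be Hom-finite over a suitable imperfect field. In particular, not every idempotent complete extriangulated category is an extension-closed subcategory of a triangulated category.*

**Theorem B.** *For every even $d\ge2$ there is a Hom-finite Krull–Schmidt $(d+2)$-angulated category with one indecomposable object that is not equivalent, as a $(d+2)$-angulated category, to a $\Sigma^d$-stable $d$-cluster tilting subcategory of any triangulated category.*

**Theorem C.** *For every $d\ge2$ there are two triangulated categories, inequivalent even as additive categories, containing $\Sigma^d$-stable $d$-cluster tilting subcategories that are equivalent as $(d+2)$-angulated categories.*

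Theorem C follows from a deformation theorem (Theorem 5.1), which also has consequences in classical homological algebra. Realization functors for t-structures are known to exist given a filtered enhancement [Be, Appendix]. The same holds for strong weight complex functors [Bo, Sn], and Bondarko conjectured that these always exist [Bo, Conjecture 3.3.3]. Schwede [Sw] asked whether an odd prime $p$ always annihilates the cone $X/p$ of $p\cdot1_X$, as it does in topological triangulated categories.

**Theorem D.** *Let $p$ be a prime and $B=\mathbb F_p[\varepsilon]/(\varepsilon^2)$. Each of the following exists.*

1. *A triangulated category $\mathcal T$ with a bounded t-structure with heart $\operatorname{mod}B$, such that no exact functor $D^b(\operatorname{mod}B)\to\mathcal T$ extends the inclusion of the heart.*
2. *A triangulated category $\mathcal T$ with a bounded weight structure with heart $\operatorname{proj}B$, such that no exact functor $\mathcal T\to K(\operatorname{proj}B)$ restricts to the inclusion on the heart.*
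3. *A triangulated category with an object $X$ such that $p\cdot1_{X/p}\ne0$.*

Three questions remain open here: Theorem B for odd $d\geq3$, Theorem A for Hom-finite categories over an algebraically closed field, and Theorem C with both ambient categories algebraic.

The use of $\mathbb Z/p^2$ is inspired by [MSS]. Twisting a suspension by an automorphism, as in Section 4, should be compared with [DM]. Sections 2–3, Section 4 and Section 5 are independent of one another.

## 2. The category $\mathcal C_n(R)$

Let $R$ be a local ring with maximal ideal $R\varepsilon$, where $\varepsilon\ne0$ is central and $\varepsilon^2=0$. Assume that $K=R/R\varepsilon$ is a commutative field. The main example is $R=\mathbb Z/p^2$ with $\varepsilon=p$.

Take objects $X_0,\dots,X_{n+1}$. For $0\le i\le n$ put
$$\operatorname{Hom}(X_i,X_{i+1})=Kd_i,\qquad \operatorname{Hom}(X_{i+1},X_i)=Kb_i,\qquad \operatorname{End}X_i=K\oplus K\omega_i.$$
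Put $\operatorname{End}X_{n+1}=R$ and $\omega_{n+1}=\varepsilon$. All other Hom-groups are zero. Define
$$b_id_i=\omega_i,\qquad d_ib_i=\omega_{i+1},$$
and extend $K$-bilinearly. All other products of two of the morphisms $d_i,b_i,\omega_i$ are zero. Endomorphisms act on these morphisms, on either side, through their residues in $K$. Composition is associative, since all products of three radical morphisms vanish.

For $0\le j<n$, adjoin a copy $W_j$ of $X_j$. Of the morphisms involving these copies, keep only:

- all morphisms $W_j\to X_i$;
- the scalar endomorphisms of $W_j$;
- the multiples of the copy $u_j\colon W_j\to W_{j+1}$ of $d_j$, for $j<n-1$.

Write $x_j\colon W_j\to X_j$ for the copy of the identity. Also put $W_n=X_n$, $x_n=1$ and $u_{n-1}=d_{n-1}x_{n-1}$. Then
$$x_{j+1}u_j=d_jx_j,\qquad u_ju_{j-1}=0,\qquad \operatorname{Hom}(W_j,W_{j-1})=0.$$

Let $\mathcal C=\mathcal C_n(R)$ be the additive hull. It is Krull–Schmidt, hence idempotent complete. For $n=1$ its quiver is $W_0\to X_0\rightleftarrows X_1\rightleftarrows X_2$.

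The complex $P=(X_0\xrightarrow{d_0}\cdots\xrightarrow{d_n}X_{n+1})$ has two self-dual properties, which can be read off from the multiplication table.

**(P1)** For every $U\in\mathcal C$, the following sequences are exact:
$$\mathcal C(U,X_0)\to\cdots\to\mathcal C(U,X_n)\to\operatorname{rad}(U,X_{n+1})\to0,$$
$$\mathcal C(X_{n+1},U)\to\cdots\to\mathcal C(X_1,U)\to\operatorname{rad}(X_0,U)\to0.$$

**(P2)** If $a\in\operatorname{End}X_0$ and $c\in\operatorname{End}X_{n+1}$ have the same residue $\lambda$, then $(a,\lambda,\dots,\lambda,c)$ is an endomorphism of $P$.

Define a biadditive functor
$$\mathbb E(U,V)=\operatorname{Hom}_K\big(\mathcal C(X_{n+1},U)/\mathrm{rad},\ \mathcal C(X_0,V)/\mathrm{rad}\big),$$
and let $\delta_0=1_K\in\mathbb E(X_{n+1},X_0)$. By (P1), $\langle P,\delta_0\rangle$ is an $n$-exangle.

Let $\operatorname{triv}_i(U)$ be the complex $U\xrightarrow1U$ in degrees $i,i+1$, with the zero extension. Call an $n$-exangle *standard* if it is isomorphic to a finite direct sum of such trivial $n$-exangles and copies of $\langle P,\delta_0\rangle$. By linear algebra, every extension is isomorphic to $\delta_0^{\oplus r}\oplus0$. So every extension $\delta$ belongs to a standard $n$-exangle. Let $\mathfrak s(\delta)$ be the homotopy class of its complex.

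**Proposition 2.1.** *The triple $(\mathcal C,\mathbb E,\mathfrak s)$ is $n$-exangulated.*

For $n=1$ this means extriangulated [HLN, Proposition 4.3].

*Proof.* We use the axioms as listed in [KMS, §3.1].

*Realization.* Every morphism $(a,c)$ of extensions lifts to a morphism between given standard $n$-exangles. It suffices to check this on summands.

- Between two copies of $P$, use (P2).
- If the source is $\operatorname{triv}_0(U)$, use $(a,d_0a,0,\dots,0)$, where $d_0$ is the differential of the target.
- If the source is $\operatorname{triv}_n(U)$, exactness of the target gives $c=d_nc_1$. Use $(0,\dots,0,c_1,c)$.
- For other trivial sources, use zero. Trivial targets are dual.

Thus two standard $n$-exangles for the same extension admit morphisms in both directions fixing the end terms. Such $n$-exangles are homotopy equivalent [HLN, Proposition 2.21]. Hence $\mathfrak s$ is well defined and satisfies (R0)–(R2).

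*(EA1).* We claim that $g$ is a deflation if and only if $\mathcal C(Z,g)$ is surjective for every indecomposable $Z\not\cong X_{n+1}$. This condition is closed under composition.

It is necessary because $\mathbb E(Z,-)=0$. Conversely, suppose that it holds. Since $\varepsilon$ factors through $X_n$, the cokernel of $\mathcal C(-,g)$ is a finite sum of copies of the simple functor at $X_{n+1}$. That functor has minimal projective presentation $d_n$. Therefore $g\cong d_n^{\oplus r}\oplus1_V\oplus(U\to0)$. This is the last map of $P^{\oplus r}\oplus\operatorname{triv}_n(V)\oplus\operatorname{triv}_{n-1}(U)$. Inflations are dual.

*(EA2).* Given $\delta\in\mathbb E(D,A)$ and $c\colon C\to D$, we need a good lift of $(1,c)\colon c^*\delta\to\delta$. Good lifts are preserved by homotopy equivalences [HLN, Corollary 2.31], so we may choose the realizing complexes.

Write $C=X_{n+1}^r\oplus C'$ and $A=X_0^r\oplus A'$ with $c^*\delta=\delta_0^{\oplus r}\oplus0$. The component of $\delta$ in $\mathbb E(D,X_0^r)$ is $\rho^*\delta_0^{\oplus r}$ for some $\rho\colon D\to X_{n+1}^r$. Modulo the radical, $\rho c$ is the projection onto $X_{n+1}^r$. Replace $C'$ by $\ker(\rho c)$ and decompose $D=c(X_{n+1}^r)\oplus\ker\rho$. Then
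$$c=1\oplus c',\qquad \delta=\delta_0^{\oplus r}\oplus\delta',\qquad c'^*\delta'=0.$$
So it suffices to treat two cases. Let $Q$ be a standard complex realizing $\delta$.

If $c=1$, use $1_Q$. Its mapping cone is a sum of trivial complexes, so it realizes $(d_0^Q)_*\delta=0$.

If $c^*\delta=0$, write $c=d_n^Qc_1$. Realize $c^*\delta$ by $\operatorname{triv}_0(A)\oplus\operatorname{triv}_n(C)$ and use the lifts described above. The automorphism $(y,z)\mapsto(-y,z+c_1y)$ of $C\oplus Q_n$ identifies the mapping cone with $Q\oplus\operatorname{triv}_{n-1}(C)$. This realizes $\delta\oplus0$, as required.

Axiom (EA2)$^{\mathrm{op}}$ is dual. ∎

## 3. Proof of Theorem A

**Theorem 3.1.** *If $\mathcal C_n(R)$ has an embedding, then the ring homomorphism $R\to K$ has a ring section.*

For $n=1$, the idea is to compare $X_2$ with the cone of $u_0\colon W_0\to X_1$. That cone must exist in $\mathcal T$, although $u_0$ is not an inflation in $\mathcal C$. The proof does not use the octahedral axiom.

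*Proof.* Let $\Delta_j$ be the triangles (1) for $P$.

**Step 1: a second tower.** We construct triangles
$$\Delta'_j\colon\quad V_{j-1}\xrightarrow{v_{j-1}}W_j\xrightarrow{i_j}V_j\xrightarrow{q_j}\Sigma V_{j-1}\qquad(1\le j\le n)$$
with $v_ji_j=u_j$ for $j<n$, together with morphisms $(z_{j-1},x_j,z_j)\colon\Delta'_j\to\Delta_j$. Start with $V_0=W_0$, $i_0=1$, $v_0=u_0$ and $z_0=x_0$.

At each stage, $V_j$ and $Z_j$ are iterated extensions of objects of $\mathcal C,\Sigma\mathcal C,\dots,\Sigma^j\mathcal C$. The vanishing condition on an embedding therefore gives:

> $(*)$ For $1\le j<n$, there are no nonzero morphisms in either direction between $\mathcal C$ and $\Sigma V_{j-1}$ or $\Sigma Z_{j-1}$. Hence, for $0\le j<n$ and $U\in\mathcal C$, a map $V_j\to U$ is determined by its composite with $i_j$, and every map $U\to V_j$ lifts along $i_j$. The same holds for $Z_j$ and $g_j$.

Given $x_jv_{j-1}=f_{j-1}z_{j-1}$, choose $\Delta_j'$ by (TR1) and $z_j$ by (TR3). If $j<n$, then $u_jv_{j-1}i_{j-1}=0$, so $u_jv_{j-1}=0$ by $(*)$. Thus $u_j=v_ji_j$ for some $v_j$. The equality $x_{j+1}v_j=f_jz_j$ holds after composing with $i_j$, hence holds by $(*)$. This completes the construction.

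Since $\mathcal C(W_j,W_{j-1})=0$, statement $(*)$ also gives
$$\mathcal T(W_j,V_{j-1})=0\qquad(1\le j\le n).\tag{2}$$

**Step 2: a non-vanishing statement.** Put $\gamma_j=g_jb_jf_j\in\operatorname{End}Z_j$, so that $\gamma_0=\omega_0$ and $\gamma_n=\varepsilon$. We have $\gamma_0z_0=\omega_0x_0\ne0$. We claim that for $1\le j\le n$,
$$\gamma_jz_j\ne g_j\eta q_j\quad\text{for every }\eta\colon\Sigma V_{j-1}\to X_j.\tag{3}$$

Suppose that equality holds for some $\eta$. Then $b_jf_jz_j-\eta q_j=f_{j-1}s$ for some $s\colon V_j\to Z_{j-1}$. Composing with $i_j$ gives $f_{j-1}si_j=\omega_jx_j$.

By $(*)$, we can write $si_j=g_{j-1}s'$ with $s'\in\mathcal C(W_j,X_{j-1})=Kb_{j-1}x_j$. Then $d_{j-1}s'=\omega_jx_j$ forces $s'=b_{j-1}x_j$. Consequently
$$0=si_jv_{j-1}=g_{j-1}b_{j-1}x_jv_{j-1}=\gamma_{j-1}z_{j-1}.$$
By induction on $j$ this is impossible, which proves (3).

**Step 3: actions.** An *action of $a\in K$* consists of $y_j\in\operatorname{End}V_j$ and $c_j\in\operatorname{End}Z_j$, for $0\le j\le n$, such that:

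- $y_0=a$ and $c_0=a$;
- $(y_{j-1},a,y_j)$ and $(c_{j-1},a,c_j)$ are endomorphisms of $\Delta_j'$ and $\Delta_j$;
- $c_jz_j=z_jy_j$.

Actions can be subtracted and composed. So the elements $c_n$ occurring in actions form a unital subring $R_0\subseteq R$. Since $c_nd_n=d_na$, the residue of $c_n$ is $a$. We show that $R_0\to K$ is bijective.

*Injectivity.* Consider an action of $0$, and suppose $y_{j-1}=0$. Then $y_ji_j=0$ and $q_jy_j=0$. Write $y_j=sq_j$. Since $q_jsq_j=0$, the map $q_js$ factors through a map $\Sigma W_j\to\Sigma V_{j-1}$. It therefore vanishes by (2). So
$$y_j=i_j\eta q_j\quad\text{for some }\eta\colon\Sigma V_{j-1}\to W_j.$$
For $j<n$ we have $\eta=0$ by $(*)$. By induction, $y_n=i_n\eta q_n$, and hence $c_nz_n=g_n\eta q_n$.

If $c_n\ne0$, then $\rho c_n=\varepsilon$ for a unit $\rho\in R$, with residue $\bar\rho$. This gives $\varepsilon z_n=g_n(\bar\rho\eta)q_n$, contradicting (3).

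For $R=\mathbb Z/p^2$ we have already reached a contradiction: multiplication by $p$ is an action of $0$ with $c_n\neq0$.

*Surjectivity.* Fix $a\in K$, and suppose that its action has been constructed up to index $j-1$. By $(*)$, we have $v_{j-1}y_{j-1}=av_{j-1}$ and $f_{j-1}c_{j-1}=af_{j-1}$. Use (TR3) to choose third components $y$ and $c$. Put $D=cz_j-z_jy$. Then
$$Di_j=0,\qquad h_jD=\Sigma(c_{j-1}z_{j-1}-z_{j-1}y_{j-1})\,q_j=0.$$
Write $D=g_js$. Since $d_jsi_j=f_jDi_j=0$, we have $si_j=\mu\omega_jx_j=\mu b_jf_jz_ji_j$ for some $\mu\in K$. Hence
$$D=g_j\mu b_jf_jz_j+g_j\eta q_j$$
for some $\eta\colon\Sigma V_{j-1}\to X_j$.

Set $c_j=c-g_j\mu b_jf_j$. This still completes an endomorphism of $\Delta_j$, because $h_jg_j=0$ and $g_j\mu\omega_j=g_jd_{j-1}\mu b_{j-1}=0$. If $j<n$, then $\eta=0$ and we set $y_j=y$. If $j=n$, set $y_n=y+i_n\eta q_n$. In both cases $c_jz_j=z_jy_j$. ∎

**Proof of Theorem A.** The ring $\mathbb Z/p^2$ gives an example with finite Hom-sets.

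For a field $k$, take $K=k(s,t)$ and $R=K\oplus K\varepsilon$, with product
$$(a+a'\varepsilon)(b+b'\varepsilon)=ab+(ab'+a'b+\partial_sa\,\partial_tb)\,\varepsilon.$$
This is an associative $k$-algebra by the Leibniz rule. Any lifts of $s$ and $t$ have commutator $\varepsilon$, so $R\to K$ has no section. The category $\mathcal C_n(R)$ is $k$-linear. If $\operatorname{char}k=p>0$, it is also linear and Hom-finite over $k(s^p,t^p)$. ∎

## 4. Proof of Theorem B

Let $d=2m\ge2$. Put
$$K=\mathbb F_2(t),\qquad\Lambda=K[x]/(x^4),\qquad\sigma(\lambda)=\lambda+x^2\,\partial\lambda/\partial t.$$
Then $\sigma$ is an $\mathbb F_2(t^2)$-algebra involution fixing $x$. Write $M_i=\Lambda/(x^i)$. A map of $\Lambda$-modules is *stably zero* if it factors through a projective.

Let $\mathcal F$ be the category of modules $\Lambda^r$. Let its suspension $\Sigma_{\mathcal F}$ fix objects and apply $\sigma$ to matrix entries. For $i=1,2,3$, consider the sequence with $d+2$ arrows
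$$N_i\colon\quad\Lambda\xrightarrow{x^i}\Lambda\xrightarrow{x^{4-i}}\Lambda\xrightarrow{x^i}\cdots\xrightarrow{x^i}\Lambda\xrightarrow{x^{4-i}}\Sigma_{\mathcal F}\Lambda.$$
Let $\mathcal N$ consist of the sequences isomorphic to finite sums of the $N_i$ and of rotations of trivial sequences. We denote the arrows of a sequence by $\partial_0,\dots,\partial_{d+1}$.

### 4.1. The angulation

**Proposition 4.1.** *The triple $(\mathcal F,\Sigma_{\mathcal F},\mathcal N)$ is $(d+2)$-angulated.*

*Proof.* We check the axioms (F1)–(F4) of [GKO]. The class $\mathcal N$ is closed under sums and rotations, and under summands by the Krull–Schmidt theorem. By Smith normal form, every morphism begins a member of $\mathcal N$. It remains to extend a commutative square $(\varphi_0,\varphi_1)$ on the first arrows of two members of $\mathcal N$ to a morphism with cone in $\mathcal N$.

Members of $\mathcal N$ unroll to acyclic complexes of projective-injective modules. Homotopy classes of chain maps between these complexes correspond to stable maps between the modules $\operatorname{coker}\partial_0$.

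Suppose that $(\varphi_0,\varphi_1)$ induces a stably zero map. Then $\varphi_0=\partial h_0+h_1\partial$ and $\varphi_1=\partial h_1+h_2\partial$ for suitable $h_0,h_1,h_2$. Extend these three maps $\Sigma_{\mathcal F}$-periodically, taking the other components to be zero. This extends $(\varphi_0,\varphi_1)$ to a null-homotopic morphism of sequences.

Homotopic morphisms of sequences have isomorphic cones. It therefore suffices to show that *every stable map between the cokernels is induced by some morphism with cone in $\mathcal N$*. We may discard trivial summands.

*(i) Maps defined over $\mathbb F_2$.* Such a map lifts to a morphism of matrix factorizations of $x^4$ over $\mathbb F_2[[x]]$. Its cone is again a matrix factorization. By Smith normal form, the cone is a sum of factorizations $(x^i,x^{4-i})$ with $0\le i\le4$. Reduce modulo $x^4$. All matrices involved are $2$-periodic and fixed by $\sigma$. We obtain a morphism of sequences with cone in $\mathcal N$.

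*(ii) Every stable map lifts to a morphism of sequences.* By (i), it suffices to lift multiplication by $\lambda\in\Lambda$ to $N_i$. Choose $j_0\in\{d,d+1\}$ with $x^2\mid\partial_{j_0}$. Use $\lambda$ in positions $j\le j_0$ and $\sigma(\lambda)$ in positions $j>j_0$. This works because $x^2(\sigma(\lambda)-\lambda)=0$.

A lift of a stable isomorphism is a homotopy equivalence of complexes with radical differentials. It is therefore an isomorphism.

*(iii) Every stable map is isomorphic to one defined over $\mathbb F_2$.* The stable category of $\Lambda$ is the category of projective modules over
$$\underline{\operatorname{End}}(M_1\oplus M_2\oplus M_3)=K\otimes_{\mathbb F_2}\Pi,$$
where $\Pi$ is the preprojective algebra of type $A_3$. This algebra is self-injective, and its socle is the square of its radical. Its non-projective indecomposable modules are therefore modules over the radical-square-zero quotient. The separated quiver of that quotient consists of two quivers of type $A_3$. Hence all modules are defined over $\mathbb F_2$.

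A map between projectives is the sum of a minimal presentation of its cokernel, an identity, and a map to zero. This proves (iii).

Lifting the isomorphisms in (iii) by (ii), and then applying (i), completes the proof. ∎

### 4.2. Three objects in an ambient category

Suppose that $\mathcal F$ is equivalent to a $\Sigma^d$-stable $d$-cluster tilting subcategory of $\mathcal T$, as a $(d+2)$-angulated category. Identify $\mathcal F$ with that subcategory, and let $X$ be its indecomposable object. Then:

- $\operatorname{End}X=\Lambda$, and $\mathcal T(X,\Sigma^jX)=0$ for $d\nmid j$;
- there is an isomorphism $\tau\colon X\to\Sigma^dX$ with $(\Sigma^d\lambda)\tau=\tau\sigma(\lambda)$;
- each $N_i$ has a tower (1), with $n=d$.

We work in the triangulated subcategory generated by $X$. Put $H_jY=\mathcal T(X,\Sigma^{-j}Y)$. The map $\tau$ gives a natural $\sigma$-semilinear bijection
$$H_{j+d}Y\cong H_jY.\tag{4}$$
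The natural map
$$\mathcal T(Y,X)\to(H_0Y)^*:=\operatorname{Hom}_\Lambda(H_0Y,\Lambda)\tag{5}$$
is bijective. Indeed, both sides are cohomological because $\Lambda$ is self-injective, and the map is bijective on shifts of $X$.

Writing $*$ for the usual extension product of subcategories, set
$$\mathcal Y=(\mathcal F*\Sigma\mathcal F*\cdots*\Sigma^m\mathcal F)\ \cap\ (\Sigma^m\mathcal F*\cdots*\Sigma^{2m}\mathcal F).$$
This subcategory contains $X$ and is stable under $G=\Sigma^{-m}$. Its objects satisfy $H_j=0$ for $m\nmid j$.

**Lemma 4.2.** *Let $Y,Z\in\mathcal Y$.*

*(a) Every $\Lambda$-linear map $H_0Z\to H_0Y$ is induced by a morphism $Z\to Y$.*

*(b) Composition through $X$ gives an injection $H_0Z\otimes_\Lambda(H_0Y)^*\to\mathcal T(Y,Z)$ with image $\{\varphi:H_m\varphi=0\}$. Moreover, $H_0\varphi=0$ if and only if $\varphi$ factors through $\Sigma^m\mathcal F$.*

*(c) The map $H_0\varphi$ is stably zero if and only if $H_m\varphi$ is.*

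*Proof.* Choose triangles $Z_{j-1}\to P_j\to Z_j\to\Sigma Z_{j-1}$ with $P_j\in\mathcal F$, $Z_0=P_0$ and $Z_m=Z$. For $0<j<m$, we have $\mathcal T(\Sigma^jX,Y)=0=\mathcal T(Y,\Sigma^jX)$, using (5).

Thus $\mathcal T(Y,P_{m-1})\to\mathcal T(Y,Z_{m-1})$ is surjective and $\mathcal T(Z_{m-1},Y)\to\mathcal T(P_{m-1},Y)$ is injective. We obtain exact sequences
$$\mathcal T(Y,P_{m-1})\to\mathcal T(Y,P_m)\to\mathcal T(Y,Z),$$
$$\mathcal T(Z,Y)\to\mathcal T(P_m,Y)\to\mathcal T(P_{m-1},Y).$$
Since $H_0\Sigma Z_{m-1}=0$, the first sequence for $Y=X$ gives a presentation $H_0P_{m-1}\to H_0P_m\to H_0Z\to0$. The second sequence now proves (a). Tensoring the presentation with $\mathcal T(Y,X)$ and using the first sequence proves the injectivity in (b).

Maps factoring through $\mathcal F$ vanish on $H_m$. Conversely, suppose $H_m\varphi=0$. By (5), the composite
$$Y\xrightarrow\varphi Z\to\Sigma Z_{m-1}\to\cdots\to\Sigma^mZ_0$$
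is zero. For $0<j<m$, the map $\mathcal T(Y,\Sigma^jZ_{m-j})\to\mathcal T(Y,\Sigma^{j+1}Z_{m-j-1})$ is injective. So $Y\to\Sigma Z_{m-1}$ is already zero, and $\varphi$ factors through $P_m$. Applying this to $G\varphi$ gives the last assertion of (b).

For (c), suppose that $H_m\varphi$ factors through a free module. By (5), it is induced by a composite $\psi\colon Y\to\Sigma^mX^r\to Z$. Then $H_0\psi=0$, and $\varphi-\psi$ factors through $\mathcal F$. Hence $H_0\varphi$ is stably zero. The converse follows by applying $G$. ∎

Put $i'=i$ if $m$ is odd, and $i'=4-i$ if $m$ is even.

**Lemma 4.3.** *There are $Y_1,Y_2,Y_3\in\mathcal Y$ with*
$$H_0Y_i\cong M_i,\qquad H_mY_i\cong M_{i'},\qquad GY_i\cong Y_{i'}.$$
*For each $\lambda\in\Lambda$, there is $\lambda_{Y_i}\in\operatorname{End}Y_i$ acting as $\lambda$ on both $H_0$ and $H_m$.*

*Proof.* Let $Y_i$ be the middle object $Z_m$ of a tower for $N_{i'}$. The first half of the tower puts it in $\mathcal F*\cdots*\Sigma^m\mathcal F$. The second half puts it in $\Sigma^{-m}\mathcal F*\cdots*\mathcal F$. Hence it lies in $\mathcal Y$. The long exact sequences give
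$$H_0Z_m\cong\operatorname{coker}\partial_{m-1}=M_i,\qquad H_mZ_m\cong\cdots\cong H_1Z_1\cong\ker\partial_0\cong M_{i'}.$$

Starting with $\lambda_0=\lambda$, use (TR3) to construct endomorphisms $(\lambda_{j-1},\lambda,\lambda_j)$ of the first $m$ triangles. The required equality $f_j\lambda_j=\lambda f_j$, for $1\le j<m$, holds after composing with $g_j$. It therefore holds, since $\mathcal T(\Sigma Z_{j-1},X)=0$. Take $\lambda_{Y_i}=\lambda_m$.

By Lemma 4.2(a), there are maps between $GY_i$ and $Y_{i'}$ that are mutually inverse on $H_0$. By (c), they are stably inverse on $H_m$. Both modules $H_m$ are indecomposable and non-projective, so these maps are isomorphisms on $H_m$ as well. They are thus isomorphisms on every $H_j$, and hence isomorphisms. ∎

### 4.3. The contradiction

Call a morphism a *ghost* if it vanishes on $H_0$ and $H_m$. Let $\Gamma_{ji}$ be the group of ghosts $Y_i\to Y_j$.

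By Lemma 4.2(b), the maps $Y_i\to Y_j$ vanishing on $H_m$ form the module $M_j\otimes_\Lambda M_i^*\cong M_{\min(i,j)}$. It is generated by $\xi_{ji}=1\otimes(1\mapsto x^{4-i})$, which acts on $H_0$ by $1\mapsto x^{4-i}$. Composition of such a map with any morphism $\varphi$ between the $Y$'s is computed by applying $H_0\varphi$ or its dual to the relevant tensor factor. Thus
$$\Gamma_{11}=K\xi_{11},\qquad\Gamma_{22}=K\xi_{22}\oplus Kx\xi_{22},\qquad\Gamma_{33}=Kx^2\xi_{33},$$
$$\Gamma_{21}=K\gamma_1,\qquad\Gamma_{23}=K\gamma_3,\qquad\text{where }\gamma_1=\xi_{21},\quad\gamma_3=x\xi_{23}.$$

For $i=1,3$, choose $\iota_i\colon Y_i\to Y_2$ with $H_0\iota_1(1)=x$ and $H_0\iota_3(1)=1$. Neither of these module maps is stably zero. Put $\alpha=x\xi_{33}$. Then
$$\iota_i\Gamma_{ii}=0,\qquad\xi_{22}\iota_i=\gamma_i,\qquad x\xi_{22}\iota_i=0,\qquad\iota_3\alpha=\gamma_3.\tag{6}$$

The endomorphism $\alpha$ acts on $(H_0,H_m)$ as $(x^2,0)$. Applying $G$ gives $\beta\in\operatorname{End}Y_{3'}$ acting as $(0,x^2)$. Define $\alpha_i,\beta_i\in\operatorname{End}Y_i$ by $\alpha_3=\alpha$, $\beta_{3'}=\beta$, and zero otherwise. Since $x^2$ kills $M_1$ and $M_2$, every $\alpha_i$ acts as $(x^2,0)$ and every $\beta_i$ acts as $(0,x^2)$.

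Say that a triple $(t_1,t_2,t_3)$, with $t_i\in\operatorname{End}Y_i$, has *type* $(a,b)\in K^2$ if every $t_i$ acts on $H_0$ as $t+ax^2$ and on $H_m$ as $t+bx^2$. The triples of this type are exactly
$$t_i=t_{Y_i}+\alpha_ia_{Y_i}+\beta_ib_{Y_i}+\text{(a ghost)}.\tag{7}$$
Let $L\subseteq K^2$ be the set of types of those triples that satisfy
$$t_2\varphi=\varphi t_i\quad\text{for all }\varphi\colon Y_i\to Y_2\text{ and }i=1,3.\tag{8}$$

**Lemma 4.4.** *There are $c_0,\kappa\in K$ such that $L=\{(a,b):a+\kappa b=c_0\}$.*

*Proof.* We first show that it suffices to test (8) on $\iota_1$ and $\iota_3$.

Let $\varphi\colon Y_i\to Y_2$. The map $H_0\iota_i$ generates $\operatorname{Hom}(M_i,M_2)$. So for some $\lambda$, the difference $\psi=\varphi-\iota_i\lambda_{Y_i}$ vanishes on $H_0$, and hence factors through $\Sigma^m\mathcal F$.

- If $H_mY_i\cong M_1$, then $\psi$ is a ghost, because stably zero maps $M_1\to M_2$ vanish.
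- If $H_mY_i\cong M_3$, then $H_m\iota_i$ is not stably zero by Lemma 4.2(c), so it is surjective. Every map from $\Sigma^m\mathcal F$ to $Y_2$ then factors through $\iota_i$, and so does $\psi$.

In both cases $\varphi=\iota_i\rho+\gamma$, with $\rho\in\operatorname{End}Y_i$ and $\gamma$ a ghost. If $t_2\iota_i=\iota_it_i$, then
$$t_2\varphi-\varphi t_i=\iota_i(t_i\rho-\rho t_i)+(t_2\gamma-\gamma t_i).$$
The first term vanishes by (6), since $t_i\rho-\rho t_i$ is a ghost. The second vanishes because both composites equal $(t+ax^2)\gamma$.

For any triple of type $(a,b)$, the difference $t_2\iota_i-\iota_it_i$ is a ghost, say $c_i\gamma_i$. By (6), varying the ghosts in (7) changes $(c_1,c_3)$ by exactly the pairs $(\mu,\mu)$ with $\mu\in K$. Thus $c_1+c_3$ depends only on $(a,b)$, and it vanishes precisely when $(a,b)\in L$.

Finally, $\iota_{3'}\beta$ is a ghost because $x^2M_2=0$. Write it as $\kappa\gamma_{3'}$. Equations (6) and (7) give $c_1+c_3=c_0+a+\kappa b$ for a constant $c_0$. ∎

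The functor $G$ fixes $Y_2$ and permutes $Y_1,Y_3$, up to isomorphism. It therefore preserves condition (8). By (4) and the identity
$$\sigma^{-1}(t+ax^2)=t+(a+1)x^2,$$
it sends triples of type $(a,b)$ to triples of type $(b,a+1)$.

Choose $(a,b)\in L$. Then $(b,a+1)$ and $(a+1,b+1)$ also lie in $L$. Comparing $(a,b)$ with $(a+1,b+1)$ gives $\kappa=1$. Comparing it with $(b,a+1)$ then gives $0=1$. This proves Theorem B. ∎

## 5. Deforming triangulated categories

Let $\mathcal T$ be an essentially small, Hom-finite, Krull–Schmidt, $\mathbb F_p$-linear triangulated category with radical $J$. Replace it by the category of matrices over a set of representatives of its indecomposables. Then $\Sigma$ is an automorphism.

Suppose that for each indecomposable $X$ we are given $\omega_X\in J(X,X)$ such that:

- $\omega_X$ composes to zero with every radical morphism, on either side;
- $\Sigma\omega_X=\omega_{\Sigma X}$;
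- $\omega_X=0$ unless $\operatorname{End}X$ has residue field $\mathbb F_p$.

Define an additive category $\mathcal T^\natural$ by replacing $\operatorname{End}X=\mathbb F_p\oplus J(X,X)$ with $\mathbb Z\oplus J(X,X)$ whenever $\omega_X\ne0$. Then $\mathcal T$ is the quotient of $\mathcal T^\natural$ by the relations $p\cdot1_X=0$. Define $\mathcal T_\omega$ to be the quotient by the relations
$$p\cdot1_X=\omega_X.$$

The elements $p\cdot1_X$ and $p\cdot1_X-\omega_X$ annihilate $J$. So each of the two ideals of relations meets $J$ trivially. It follows that $\mathcal T_\omega$ is Krull–Schmidt with the same radical $J$, and that $\mathcal T_\omega/J=\mathcal T/J$. The functor $\Sigma$ acts on all three categories.

A *minimal triangle* is a distinguished triangle of $\mathcal T$ whose three maps lie in $J$. It is also a diagram in $\mathcal T_\omega$. A *contractible triangle* is a finite sum of rotations of triangles $U\xrightarrow1U\to0\to\Sigma U$. Every distinguished triangle of $\mathcal T$ is isomorphic to the sum of a minimal triangle and a contractible one.

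**Theorem 5.1.** *The category $\mathcal T_\omega$ is triangulated, with distinguished triangles those isomorphic to a sum of a minimal triangle and a contractible one.*

For $\mathcal T=\operatorname{proj}\mathbb F_2[\varepsilon]/(\varepsilon^2)$ and $\omega=\varepsilon$, this recovers the triangulation of $\operatorname{proj}\mathbb Z/4$ from [MSS].

*Proof.* Call morphisms of $\mathcal T$ and $\mathcal T_\omega$ *companions* if they have a common lift to $\mathcal T^\natural$. Companions have the same composites with radical morphisms. One is invertible, or radical, if and only if the other is. In particular, the class of minimal triangles is closed under isomorphisms in $\mathcal T_\omega$.

*(TR1) and (TR2).* Rotation invariance is clear. Every morphism of $\mathcal T_\omega$ is isomorphic to $1\oplus f$ with $f$ radical. In $\mathcal T$, the map $f$ is isomorphic to the sum of a zero map and the first map of a minimal triangle. Taking companions gives the same conclusion in $\mathcal T_\omega$. This proves (TR1).

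*Exactness.* Let $f,g$ be consecutive maps in a minimal triangle, and suppose $g\varphi=0$ in $\mathcal T_\omega$. A companion of $\varphi$ is killed by $g$, so it factors through $f$ and is radical. Thus $\varphi$ lies in $J$ and can itself be regarded as a morphism of $\mathcal T$. It factors through $f$ there, and hence in $\mathcal T_\omega$ by taking a companion. Together with the dual argument, this shows that representable functors are exact on our triangles.

*(TR3) and (TR4).* Given (TR1) and (TR2), these axioms together are equivalent to the following statement [N1, Theorem 1.8; N2, Proposition 1.4.6]: every commutative square $(a,b)$ on the first maps of two distinguished triangles extends to a morphism $(a,b,c)$ with distinguished mapping cone.

A component of $(a,b)$ with contractible source or target extends by exactness, and its extension is null-homotopic. Homotopic morphisms have isomorphic cones. We may therefore assume that both triangles are minimal.

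Call a matrix *normal* if it has the form $E+r$, where $r$ is radical and $E$ is a partial permutation matrix whose nonzero entries are identities. A normal matrix defines a morphism in each of the three categories. By linear algebra modulo $J$, any morphism of $\mathcal T$ or $\mathcal T_\omega$ becomes normal after applying automorphisms to its source and target.

Make $a$ and $b$ normal in $\mathcal T_\omega$. The two triangles remain minimal. Commutativity of the square is an equation in $J$, so it also holds in $\mathcal T$. Choose $c$ in $\mathcal T$ so that the cone of $(a,b,c)$ is distinguished.

Now make $c$ normal by automorphisms of the two third objects. Their companions change the two triangles in exactly the same way in $\mathcal T_\omega$, and leave $a,b$ untouched. We may thus assume that $a,b,c$ are all normal. They form a morphism of triangles in $\mathcal T^\natural$, since the required equations lie in $J$.

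Consider its mapping cone in $\mathcal T^\natural$. Each of the three maps of the cone has one square block of the form $1+r$ with $r\in J$, and all its other entries lie in $J$. These blocks are invertible in $\mathcal T^\natural$, because $r$ is nilpotent. They involve disjoint summands, since each goes from the source triangle to the target triangle.

Gaussian elimination in $\mathcal T^\natural$ therefore splits the cone as a contractible triangle plus a triangle $\Delta$ with all maps in $J$. In $\mathcal T$, the triangle $\Delta$ is a summand of a distinguished triangle, so it is a minimal triangle. The same splitting, read in $\mathcal T_\omega$, shows that the cone is distinguished there. ∎

Three facts follow directly from the construction.

- The same Hom-groups vanish in $\mathcal T$ and in $\mathcal T_\omega$.
- The same triples of objects occur in distinguished triangles.
- The full additive subcategory on the indecomposables with $\omega_X=0$ is unchanged.

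The next standard consequence of Serre duality supplies the elements $\omega_X$. Write $D$ for the $\mathbb F_p$-dual.

**Lemma 5.2.** *Let $Y$ be indecomposable with residue field $\mathbb F_p$ and $J(Y,Y)\ne0$. Suppose that $\mathcal T(Y,-)\cong D\mathcal T(-,Y)$. Then the socle of $\operatorname{End}Y$ is one-dimensional, lies in $J$, and annihilates $J$ on both sides.*

*Proof.* There is a linear form $\operatorname{tr}$ on $\operatorname{End}Y$ such that $\operatorname{tr}(gf)$ is a perfect pairing between maps $f\colon Y\to Z$ and $g\colon Z\to Y$. So $\operatorname{End}Y$ is a local Frobenius algebra. Its left and right socles agree and are spanned by one radical element $\omega$.

If $f$ is radical, then $gf\omega=0$ for all $g$, so $f\omega=0$. The other side is dual. ∎

### Proof of Theorem C

Let $A$ be the path algebra over $\mathbb F_2$ of the linearly oriented quiver $A_{d+1}$, modulo paths of length two. It is derived equivalent to that path algebra, has global dimension $d$, and has the $d$-cluster tilting module $A\oplus DA$. By [Iy, Theorem 1.21],
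$$\mathcal U=\operatorname{add}\{\Sigma^{dj}(A\oplus DA):j\in\mathbb Z\}$$
is $d$-cluster tilting in $D^b(\operatorname{mod}A)$.

Let $\nu$ be the Serre functor and $U$ the simple projective module. The objects $U,\nu U,\dots,\nu^{d+1}U$ are the indecomposable summands of $A\oplus DA$, and $\nu^{d+2}U\cong\Sigma^dU$. So the indecomposables of $\mathcal U$ form one $\nu$-orbit. Moreover, $\operatorname{Hom}(U,\nu^jU)$ is one-dimensional for $j=0,1$ and zero otherwise.

By Keller's theorem [Ke], the orbit category $\mathcal T=D^b(\operatorname{mod}A)/\nu$ is triangulated. It is Hom-finite and satisfies $\mathcal T(Y,-)\cong D\mathcal T(-,Y)$. For indecomposable $Y$, the graded algebra
$$\operatorname{End}_{\mathcal T}Y=\bigoplus_j\operatorname{Hom}(Y,\nu^jY)$$
has degree-zero part $\mathbb F_2$ and nonzero degree-one part. It is therefore local, with residue field $\mathbb F_2$ and nonzero radical.

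Since $\mathcal U$ is $\nu$-stable, its image $\mathcal G=\operatorname{add}X$ is a $\Sigma^d$-stable $d$-cluster tilting subcategory. Here $X$ is the image of $U$, and $\operatorname{End}X=\mathbb F_2[\varepsilon]/(\varepsilon^2)$.

Some indecomposable of $\mathcal T$ is not a shift of $X$. Otherwise $D^b(\operatorname{mod}A)$ would be the product of $\mathcal U,\dots,\Sigma^{d-1}\mathcal U$, although it is connected and $d\geq2$.

Put $\omega_Y=0$ for shifts of $X$. For every other indecomposable $Y$, let $\omega_Y$ be the unique nonzero socle element of $\operatorname{End}Y$. Uniqueness makes this family $\Sigma$-invariant. By Lemma 5.2 and Theorem 5.1, $\mathcal T_\omega$ is triangulated. It contains the same $\Sigma^d$-stable $d$-cluster tilting subcategory $\mathcal G$. The category $\mathcal T$ is annihilated by $2$ and $\mathcal T_\omega$ is not, so they are inequivalent.

It remains to see that $(\mathcal G,\Sigma^d)$ has only one $(d+2)$-angulation. In any angulation, each angle is a sum of trivial angles and an angle with radical maps. By exactness, the latter has first map isomorphic to $\varepsilon^{\oplus r}$. It is determined by this map, because an extension of the identity square is a homotopy equivalence of complexes with radical differentials. For $r=1$ the angle must be $(\varepsilon,\dots,\varepsilon)$, since $\varepsilon$ is the only nonzero radical endomorphism of $X$. Thus the two induced angulations agree. ∎

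### Proof of Theorem D

Let $\mathcal T=D^b(\operatorname{mod}B)$, and let $Y$ be the complex $B\xrightarrow\varepsilon B$. It fits into a minimal triangle
$$B\xrightarrow\varepsilon B\to Y\to\Sigma B.\tag{9}$$
The ring $\operatorname{End}Y$ is local and two-dimensional. Since $B$ is symmetric and both $B$ and $Y$ are perfect, Lemma 5.2 applies to both objects. Choose a nonzero socle element $\omega_Y$, put $\omega_{\Sigma^jY}=\Sigma^j\omega_Y$, and put $\omega=0$ elsewhere. Then $p\cdot1_Y\ne0$ in $\mathcal T_\omega$.

**(1)** The axioms of a bounded t-structure involve only shifts, vanishing of Hom-groups, and the objects in triangles. So the standard t-structure persists in $\mathcal T_\omega$, with unchanged heart $\operatorname{mod}B$.

An exact functor $D^b(\operatorname{mod}B)\to\mathcal T_\omega$ extending the inclusion of the heart would send $Y$ to a cone of $\varepsilon$. By (9), that cone is isomorphic to $Y$. This is impossible, because $p\cdot1_Y$ vanishes in the source but not in the target.

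**(2)** The perfect complexes form a triangulated subcategory $\mathcal P_\omega\subseteq\mathcal T_\omega$. The standard bounded weight structure persists there for the same reason, with heart $\operatorname{proj}B$. The object $B$ generates $\mathcal P_\omega$, and $\mathcal P_\omega(B,\Sigma^jB)=0$ for $j\ne0$.

An exact functor $\mathcal P_\omega\to K(\operatorname{proj}B)$ restricting to the inclusion on the heart would therefore be fully faithful, by the five lemma. But it would kill $p\cdot1_Y\ne0$.

**(3)** Enlarge the family by also setting $\omega_{\Sigma^jB}=\Sigma^j\varepsilon$. In the resulting triangulated category, $p\cdot1_B=\varepsilon$. Hence $B/p\cong Y$ by (9), and $p\cdot1_{B/p}\ne0$. ∎
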